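# Transmission plateau on all polynomial length scales in the 2D quantum percolation model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum particle is sent between opposite corners of an $L\times L$ square lattice whose sites are missing with probability $q$. Simulations by Islam and Nakanishi indicated that at low dilution the mean transmission levels off at a positive value as $L$ grows. We prove that this plateau exists as $q\to0$ and extends beyond every power of the mean free path $1/q$. For each energy $-2<E<2$ that is not an algebraic integer, there is a constant $c(E)>0$ such that the transmission exceeds $c(E)$ with probability at least $c(E)$, whenever $q^{-A_1}\le L\le q^{-A_2}$ and $q$ is small enough. The exponents $1<A_1<A_2$ are arbitrary, and $c(E)$ does not depend on them. The energy is real and fixed, and no energy average is taken. The limit $L\to\infty$ at fixed $q$ is not decided.

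## I. Introduction

A classical particle crosses a diluted lattice whenever the occupied sites contain a path. A quantum particle need not, because waves scattered by different vacancies interfere. Whether this interference always stops the particle in two dimensions has long been disputed.

One-parameter scaling predicts localization at any dilution [1], and transfer-matrix work supported this [2]. Series expansions [3] and entropy calculations [4] pointed instead to a transition. Islam and Nakanishi [5] computed the corner-to-corner transmission for $L\le180$. At low dilution they found it best fitted by a decaying term plus a constant offset, which they read as delocalization. Dillon and Nakanishi [6] found the same for $L\le891$.

Rigorous work on quantum percolation has dealt mainly with the density of states [7,8] and with trees [9]. More is known for a weak random potential. Polynomial lower bounds on the localization length were obtained in Refs. [10,11] and improved in Ref. [12]. A recent preprint treats delocalization and level statistics in finite volume [13]. Two others claim pure point spectrum in two dimensions, and absolutely continuous spectrum in higher dimensions, for uniformly distributed potentials [14,15]. For two-dimensional band matrices an exponential lower bound on the localization length is known [16].

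A vacancy, however, is an infinite barrier and is never a weak scatterer. Moreover, resolvent estimates above the level spacing do not determine the transmission at a given real energy. To our knowledge, no lower bound of order one on this transmission has been proved beyond the mean free path, for vacancies or for a weak potential.

In this work we prove such a bound in the geometry of Ref. [5]. We reveal the vacancies gradually and represent those not yet revealed by an absorbing potential, as in the coherent potential approximation [17]. Following a resolvent along such a flow is a method from random matrix theory [16,18]. We monitor the entrywise square of the resolvent, the fourth moments of its rows, and the Laplacian supplied by the Ward identity. These three controls are also used in Ref. [15] and have precursors in Ref. [12]. What we add is the treatment of infinite barriers and open boundaries, and a repeated thinning that removes the absorption completely while losing only a constant.

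Section II describes the model and the approach. Section III states and proves the result, and Section IV summarizes it.

## II. Quantum Percolation Model and Analytical Approach

Let $\Lambda=\{1,\dots,L\}^2$, with corners $a=(1,1)$ and $b=(L,L)$. Sites are vacant independently with probability $q$. As in Ref. [5], the nine sites nearest to each of these corners are always kept. If $Y$ is the set of vacancies, then
$$H_Y=\sum_{\langle xy\rangle\subset\Lambda\setminus Y}|x\rangle\langle y|+\text{h.c.}$$
Semi-infinite chains with unit hopping are attached at $a$ and $b$. Eliminating them gives the transmission coefficient [19]
$$T(E)=(4-E^2)|\mathcal G_{ab}|^2,\qquad \mathcal G=\big[H_Y-E+\sigma(|a\rangle\langle a|+|b\rangle\langle b|)\big]^{-1},\tag{1}$$
where $\sigma=(E-i\sqrt{4-E^2})/2$.

Throughout, $E\in(-2,2)$ is not an algebraic integer; in particular $E\neq0$. Eigenvalues of finite graphs are algebraic integers, so $H_Y-E$ is always invertible. It stays invertible if we add diagonal entries with negative imaginary part, since a null vector would have to vanish at those sites.

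### A. The clean lattice

Let $G_\infty(x;z)$ be the Green function of $\mathbb Z^2$, with dispersion $e(k)=2\cos k_1+2\cos k_2$. Put $m=G_\infty(0;E+i0)$, so that $\operatorname{Im}m>0$.

The Fermi curve $e=E$ has nonvanishing curvature. Stationary phase on the level curves of $e$, followed by integration over the level, gives the following standard estimates (see Ref. [20] for real $z$). Uniformly for $z$ near $E$ with $\operatorname{Im}z\ge0$,
$$|G_\infty(x;z)|\le C(1+|x|)^{-1/2}(1+|x|\operatorname{Im}z)^{-10},\tag{2}$$
$$G_\infty(x;z)=|x|^{-1/2}\big[\alpha(\hat x)e^{i|x|\varphi(\hat x,z)}+O(|x|^{-1}+|z-E|)\big].\tag{3}$$
Here $\alpha\ne0$ and $\varphi$ are smooth, and $\operatorname{Im}\varphi\ge0$. Up to a sign and a linear term, $|x|\varphi(\hat x,E)$ is the support function of the Fermi curve. Its Hessian therefore has rank one and size $\asymp1/|x|$. For fixed $x$, $G_\infty$ is Lipschitz in $z$.

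### B. Partly decided samples

A *state* consists of a set $Y$ of known vacancies, a set $U$ of $N$ undecided sites, and a number $s>0$. Given the state, the sites of $U$ are vacant independently with probability $1-e^{-s}$, and all sites outside $Y\cup U$ are present. We always have $a,b\notin Y\cup U$, and we write $\bar U=U\cup\{a,b\}$.

To a state we attach the complex symmetric matrix
$$g=\big[m(H_Y-E)+s1_U\big]^{-1},$$
extended by zero on $Y$. We write $X[S,S']$ and $X[S]$ for submatrices. Unless stated otherwise, matrix products and norms are taken over $U$, and $g_x=(g_{yx})_{y\in U}$. The resolvent identity gives the Ward identity and a norm bound:
$$w_x:=s\|g_x\|^2=\frac{\operatorname{Im}(mg_{xx})}{\operatorname{Im}m},\qquad \|g\|\le \frac Cs.\tag{4}$$

On $U$ define
$$F_{xy}=|g_{xy}|^2,\qquad P=sF,\qquad Q_{xy}=g_{xy}^2,\qquad W=\operatorname{diag}(w/s)-F.$$
We identify real symmetric matrices with their forms on real functions. Then $W$ is a graph Laplacian:
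$$W(f,f')=\tfrac12\sum_{x,y}F_{xy}[f(x)-f(y)][f'(x)-f'(y)].$$

Suppose that $U$ is divided into cells $Z$ of $\asymp M$ sites each, arranged as a $2^i\times2^i$ array. A single cell is allowed. Let $\Pi$ replace $f$ by its mean $f_Z$ on each cell, let $\Pi^\perp=1-\Pi$, and put
$$\mathcal E(f)=\|\Pi^\perp f\|^2+M\sum_{Z\sim Z'}(f_Z-f_{Z'})^2,$$
where the sum is over adjacent cells. The projection on constant functions is denoted by $\Pi_U$.

### C. Conventions and concentration

Each argument has a small parameter $\varepsilon$, and all dimensions are bounded by a power of $1/\varepsilon$. The letters $C,c$ denote constants. The notations $X\lesssim X'$ and $X=\tilde O(X')$ allow in addition a fixed power of $\log(1/\varepsilon)$.

We use the matrix Freedman inequality [21,22] in the following form. Suppose that the increments $J$ of a rectangular matrix martingale have norm at most $v$, and that the predictable sums of $J^*J$ and $JJ^*$ have norm at most $v^2$. Then the martingale is $\tilde O(v)$ at all times, except with probability smaller than any fixed power of $\varepsilon$. We call this *high probability*.

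The inequality covers independent sums and compensated Poisson sums. For a scalar martingale, a union bound over dyadic values lets us use the actual predictable variance.

We will need one consequence. If the rows and columns of $X$ have norm at most $\nu$, and $S$ contains each index independently with probability $\rho$, then with high probability
$$\|X[S]\|\lesssim\rho\|X\|+\nu.\tag{5}$$
By the polar decomposition it suffices to prove this for $|X|$ and $|X^*|$, whose diagonal entries are at most $\nu$. For $|X|$, apply the inequality to $\sum_{y\in S}|X|^{1/2}|y\rangle\langle y||X|^{1/2}$, and likewise for $|X^*|$.

## III. Analytical Results

### A. The transmission plateau

**Theorem.** *Let $E\in(-2,2)$ not be an algebraic integer. There is $c(E)>0$ with the following property. For any $1<A_1<A_2$ there is $q_0>0$ such that, for $0<q<q_0$ and $q^{-A_1}\le L\le q^{-A_2}$,*
$$\operatorname{Prob}\big(T(E)\ge c(E)\big)\ge c(E).$$
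*In particular, $\langle T(E)\rangle\ge c(E)^2$.*

The theorem covers every noninteger rational energy in the band of the leads. This includes all the energies listed in Ref. [5] except $E=1$.

For a fixed exponent $A$, call a state *$\varepsilon$-regular* if $N\le\varepsilon^{-A}$, $s\le\varepsilon^{10}$, and $U$ has a division into cells with $sM\ge\varepsilon^{-10}$ such that the following hold.

- **(R1)** $|g_{xy}-\delta_{xy}|\le\varepsilon^2$ for $x\in\bar U$ and $y\in U$. The entries of $g[\{a,b\}]$ are bounded by a constant depending only on $E$.
- **(R2)** $\|sQ\|\le1-\gamma$, with $\gamma\gtrsim1$.
- **(R3)** $sW\gtrsim\mathcal E$.

The proof passes from state to state by revealing information about the sample, using auxiliary randomness where needed. It rests on three propositions.

**Proposition 1.** *With probability tending to one as $q\to0$, one can reach an $\varepsilon$-regular state with $\varepsilon=q^{1/500}$ and $A=1000A_2$. In it, $g[\{a,b\}]$ tends to a limit depending only on $E$, and $w_a,w_b$ tend to a positive constant.*

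**Proposition 2.** *Let $\varepsilon$ be small. From an $\varepsilon$-regular state with $N$ undecided sites one can reach, with high probability, a state with $s=s_*:=\varepsilon^{-3}/N$ and at least $N/2$ undecided sites. The surviving entries of $g[\bar U]$ change by at most $\varepsilon$, and in the new state*
$$\|P-\Pi_U\|\le\varepsilon^{1/50},\qquad\|sQ\|\le\varepsilon^{1/3}.$$

**Proposition 3.** *Consider a state in which $g[\bar U]$ has bounded entries, $N\le\varepsilon^{-A}$, $sN\ge1$ and $s\le\varepsilon$. Let $s\le s'\le s^{0.9}$. With high probability one can reach a state $(Y,U',s')$ with $s'|U'|\asymp sN$, in which the surviving entries of $g[\bar U]$ change by $\tilde O(s^{0.3})$ and*
$$\|P'-\Pi_{U'}\|\lesssim\|P-\Pi_U\|+s^{0.3},\qquad\|s'Q'\|\lesssim\|sQ\|+s^{0.3}.$$

The product $sN$ is roughly the number of vacancies still to be revealed. Proposition 2 lowers it to $\varepsilon^{-3}$. Proposition 3 then lowers $N$, so that Proposition 2 can be used again with a larger $\varepsilon$.

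### B. The scale of the mean free path

We prove Proposition 1. Put $\rho=q^{0.9}$, $R=q^{-0.01}$ and $\lambda=\log(1/q)$. Define $s\asymp q^{0.1}$ by $\rho(1-e^{-s})=q$.

Mark each site independently with probability $\rho$, and declare the unmarked sites present. Call a marked site *bad* if it lies within distance $R$ of another marked site or of the boundary. Decide the bad sites now: each is vacant with probability $1-e^{-s}$, unless it is one of the eighteen protected sites. This defines $Y$, and $U$ consists of the other marked sites.

With probability tending to one, the following statements hold.

1. Every square of side $q^{-0.4}$ has at most $n=n(A_2)$ marked sites.
2. Every square of side $r$ has $\tilde O(1+\rho r^2)$ marked sites and $\tilde O(R^2+R^2\rho^2r^2+\rho Rr)$ bad sites.
3. Every square in $\Lambda$ of side $r\ge q^{-1/2}$ has $(1+o(1))\rho r^2$ sites of $U$.
4. No vacancy lies within distance $R$ of $a$ or $b$.

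These follow from union and Chernoff bounds. To count bad sites, split the lattice into $O(R^2)$ sublattices on which badness is independent.

Put $\omega(r)=(1+r)^{-1/2}(1+qr)^{-10}$. Summing statements 1 and 2 over dyadic distances gives, for every $x$ and $0\le r\le q^{-0.3}$,
$$\sum_{y\text{ bad},\ |x-y|\ge r}\omega(|x-y|)\lesssim(1+r)^{-1/2}.\tag{6}$$

Let $z=E-\rho s/m$, so that $\operatorname{Im}z\asymp q$, and let $g^0=m^{-1}(H_\emptyset-z)^{-1}$. Write $d(x)$ for the distance from $x$ to the complement of $\Lambda$. The method of images, Eq. (2) and $L\ge1/q$ give
$$|g^0_{xy}|\le C\omega(|x-y|),\qquad |g^0_{xy}-m^{-1}G_\infty(x-y;z)|\le C\omega(d(x)).\tag{7}$$
The first bound persists when $\operatorname{Im}z$ is raised to any value up to a small constant.

**Step 1: small groups of vacancies do not resonate.** We claim that $\|g^0[S]^{-1}\|\le C_n$ for all $|S|\le n$ and small $q$.

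Suppose this fails along a sequence $q\to0$. Along a subsequence, $S$ splits into groups of fixed shape that move infinitely far apart. Each group stays at a fixed distance from each wall or recedes from it. By Eq. (2), the matrix converges to a block-diagonal one, and some block has a null vector.

Reflect this vector oddly in the walls that stay nearby. We obtain a finitely supported $v\neq0$ such that $\psi=G_\infty(E+i0)v$ vanishes on the support of $v$. Then $\operatorname{Im}\langle v,\psi\rangle=0$, so $\hat v$ vanishes on the Fermi curve.

The Laurent polynomial $e(k)-E$ is irreducible. Indeed, as a quadratic in $e^{ik_2}$ its discriminant is $(2\cos k_1-E)^2-4$, which has simple roots for $0<|E|<2$. Hence $e-E$ divides $\hat v$, and $\psi\ne0$ has finite support. (This is the usual lattice Rellich argument [20].) Since $v$ vanishes on the support of $\psi$, the function $\psi$ is an eigenvector of a finite graph with eigenvalue $E$. This contradicts the choice of $E$.

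Now link vacancies at distance at most $q^{-0.3}$. By statement 1, each linked group has at most $n$ sites. By Eq. (6), the entries between groups form a matrix of norm $o(1)$. Thus $\|g^0[Y]^{-1}\|\le C$.

**Step 2: comparison with $g^0$.** In this step matrices act on all of $\Lambda$. Let $\Gamma=|g^0|^{1/2}$. For real $t$,
$$|t-z|^{-1}\le C+C\sum_\eta\operatorname{Im}(t-\operatorname{Re}z-i\eta)^{-1},$$
with $\eta$ dyadic between $\operatorname{Im}z$ and a small constant. Hence Eqs. (6) and (7) give $\|\Gamma|y\rangle\|\lesssim1$ for all $y$, and $\|\Gamma1_{\rm bad}\|\lesssim1$.

The independent terms of $s\Gamma(1_{\rm marked}-\rho)\Gamma$ have norm $\tilde O(s)$. Their total variance is $\tilde O(s^2\rho/q)=\tilde O(s)$. Therefore
$$\|\Gamma(s1_U-\rho s)\Gamma\|\lesssim\sqrt s,\qquad s\|\Gamma1_U\|^2\lesssim1.$$
Since $g^0$ equals $\Gamma\cdot(\text{unitary})\cdot\Gamma$, a Neumann series gives
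$$g^1:=[m(H_\emptyset-E)+s1_U]^{-1}=g^0+\Gamma\Theta\Gamma,\qquad\|\Theta\|\lesssim\sqrt s.$$

It follows that $\|g^1[Y]^{-1}\|\le C$ and $\sqrt s\,\|g^1[Y,U]\|\lesssim1$. By Eq. (6), also $\|g^1[x,Y]\|\lesssim R^{-1/2}$ for $x\in\bar U$. Inserting the vacancies through $g=g^1-g^1[\cdot,Y]\,g^1[Y]^{-1}g^1[Y,\cdot]$, we obtain for $x,x'\in\bar U$
$$|g_{xx'}-g^0_{xx'}|\lesssim R^{-1/2},\qquad \sqrt s\,\|(g-g^0)[x,U]\|\lesssim R^{-1/2}.\tag{8}$$

As $R^{-1/2}=\varepsilon^{5/2}$, Eqs. (7) and (8) prove (R1). Moreover, $g_{ab}\to0$, and $mg_{aa}$ and $mg_{bb}$ tend to the corner Green function of a quadrant. Its imaginary part is a positive multiple of $\int\sin^2k_1\sin^2k_2\,\delta(e-E)\,dk>0$. This proves the statements about the corners.

**Step 3: proof of (R3).** Take as cells the parts of $U$ in a $2^i\times2^i$ array of rectangles with sides $\asymp1/q$. Then $M=\rho/q^2$ and $sM\asymp1/q$.

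Let $r=1/(q\lambda^3)$, and call $x\in U$ *inner* if $d(x)\ge\lambda r$. For distinct inner sites with $|x-y|\le3r$, Eqs. (3) and (7) give $|g^0_{xy}|^2\ge c/r$. By Eq. (8), for each inner $x$ all but $o(\rho r^2)$ of these $y$ satisfy $P_{xy}\ge cs/r$.

Consider a square of side $r$ in the inner region. Any two of its undecided sites are both joined by such links to at least half of the others. Comparing them through these common partners, and using $\rho sr\asymp\lambda^{-3}$, we get
$$\min_\mu\sum_x[f(x)-\mu]^2\lesssim\sum_{x,y}P_{xy}[f(x)-f(y)]^2,\tag{9}$$
with sums over that square. By chaining overlapping squares, Eq. (9) also holds for the inner sites of the $O(\lambda/q)$-neighborhood of any cell.

Next let $x\in U$ not be inner. By Eqs. (7) and (8) and statements 2 and 3, the row $P_{x\cdot}$ gives mass at most $Cq\lambda r\cdot\lambda+o(1)=o(1)$ to sites that are not inner. It gives mass $o(1)$ to sites beyond distance $\lambda/q$. Its total mass is $w_x=1+o(1)$. Hence
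$$[f(x)-\mu]^2\le C\sum_yP_{xy}[f(x)-f(y)]^2+C\sum_{y\text{ inner},\,|x-y|\le\lambda/q}P_{xy}[f(y)-\mu]^2 .$$
The column sums of $P$ are bounded. So the variance of $f$ on any two adjacent cells is $\tilde O$ of the right side of Eq. (9) on their neighborhood. Summing over pairs of adjacent cells proves (R3).

**Step 4: proof of (R2).** Let $Q_\infty$ be convolution with $m^{-2}G_\infty(x;z)^2$. We first show that $\|Q_\infty\|\lesssim q^{-2/3}$ by bounding its Fourier series.

By Eq. (2), the terms with $|x|>q^{-1.1}$ contribute $O(1)$. For the others insert Eq. (3), whose error terms contribute $\tilde O(q^{-0.1})$. Split a dyadic shell $|x|\asymp\ell$ into finitely many sectors, in each of which the second derivative of $|x|\varphi(\hat x,E)$ along one axis is $\asymp1/\ell$. Along each lattice line the amplitude has size and variation $O((1+q\ell)/\ell)$. Van der Corput's second-derivative test therefore bounds the shell by $C\ell^{1/2}(1+q\ell)\le Cq^{-0.65}$.

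The rows of $Q_\infty$ have norm $\tilde O(1)$. Equation (5), applied to the marked sites, now gives $\|sQ_\infty[U]\|\lesssim s$.

Let $\chi$ be the indicator of $d(x)\ge\kappa/q$, where $\kappa$ is a power of $\lambda$ chosen below. By Eqs. (7) and (8), the matrix $s\chi(Q-Q_\infty[U])$ has absolute row sums $\tilde O(\kappa^{-10})$ and column sums $\tilde O(1)$. Thus $\|s\chi Q\|\lesssim\kappa^{-5}$, and
$$\|sQ\|\le\|(1-\chi)P(1-\chi)\|+\tilde O(\kappa^{-5}).$$

The first term is the largest eigenvalue of a nonnegative matrix. If $f$ is supported where $\chi=0$, then $\|f\|^2\le C\kappa^3\mathcal E(f)$. To see this, join each cell of that layer to a cell beyond it by a path of length $C\kappa$, using each edge at most $C\kappa^2$ times. Such cells exist because $L\ge q^{-A_1}$.

Since $P=w-sW$ and $w=1+O(\varepsilon^2)$, (R3) shows that the first term falls short of $1$ by $\gtrsim\kappa^{-3}$. The logarithmic factors in these two bounds do not depend on $\kappa$. Taking $\kappa$ to be a large power of $\lambda$ proves (R2). ∎

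### C. Scales beyond the mean free path

We prove Proposition 2. Give each site of $U$ an independent Poisson clock of rate one, and make the site vacant ("dead") when its clock rings. At time $t$ we have a state with $s=s_0-t$, where $s_0$ is the initial value. We run until $s=s_*\le C\varepsilon^7s_0$. The index set $U$ is kept fixed, with zero rows at dead sites.

For live $y$ put $\zeta_y=1/g_{yy}$ and $u_y=1-\zeta_y$; at dead sites put both equal to zero. Between rings $dg/dt=g^2$, and a ring at $y$ adds $-\zeta_yg_{xy}g_{yx'}$ to $g_{xx'}$. Thus, with $\tilde N_y$ the compensated clocks,
$$dg_{xx'}=(gug)_{xx'}\,dt-\sum_y\zeta_yg_{xy}g_{yx'}\,d\tilde N_y.\tag{10}$$

Let $\tau$ be the first time at which an entry between live sites of $\bar U$ has moved by more than $\varepsilon$, or some cell has lost more than a fraction $\varepsilon^2$ of its sites. With high probability the second event never occurs, because $s_0\le\varepsilon^{10}$ and $s_0M\ge\varepsilon^{-10}$. All stochastic integrals are stopped at $\tau$.

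Write $D_y=\operatorname{diag}(g_y)$. For $t<\tau$, Eq. (4) and $\sqrt s\le\varepsilon$ give, for live $y$,
$$|u_y|+|w_y-1|\le C\varepsilon,\qquad\|D_yg\|\le C\varepsilon/s,\qquad\|(1-w)\Pi\|\le C\varepsilon.\tag{11}$$
The last bound also holds for cells obtained by merging the original ones. Steps 1 to 3 below concern times $t<\tau$.

**Step 1: the matrices $Q$ and $F$.** A ring at $y$ changes $Q$ by
$$J_y=-2\zeta_yD_ygD_y+\zeta_y^2Q_yQ_y^{\mathsf T},$$
where $Q_y$ is the $y$th column. It changes $F$ by $-2\operatorname{Re}(\zeta_yD_y\bar gD_y)+|\zeta_y|^2F_yF_y^{\mathsf T}$.

In both cases Eq. (11) gives $\|J_yv\|\le C(\varepsilon/s)\|D_yv\|$. Also $\sum_y\|D_yv\|^2\le C\|v\|^2/s$. So the jumps have norm at most $C\varepsilon/s$, and the variance rate is at most $C\varepsilon^2/s^3$.

With $\circ$ the entrywise product, the drifts are
$$2g\circ(gug)+Q\zeta^2Q,\qquad 2\operatorname{Re}\,\bar g\circ(gug)+F|\zeta|^2F.\tag{12}$$
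Their first terms have absolute row sums at most $2\|g_x\|\,\|gug_x\|\le C\varepsilon/s^2$. The drifts are therefore $Q^2$ and $F^2$, up to $O(\varepsilon/s^2)$ in norm. Freedman's inequality on dyadic ranges of $s$ yields
$$\|Q(t)\|\le\frac{1-\gamma}{s_0}+\int_0^t\|Q\|^2dt'+\tilde O(\varepsilon/s).$$

The function $(s+\gamma s_0/2)^{-1}+\varepsilon^{1/2}/s$ satisfies the reverse inequality strictly, since the initial margin $\gamma/(2s_0)$ absorbs the cross term of its square. Hence
$$\|sQ\|\le\frac{s}{s+\gamma s_0/2}+\varepsilon^{1/2}.\tag{13}$$
The absolute row sums of $Q$ are at most $(1+C\varepsilon)/s$. For fixed $p\ge2$, Riesz–Thorin interpolation then gives
$$\int\|Q\|_{p\to p}\,dt\le2\int\|sQ\|^{2/p}\frac{ds}s\le2\log(2/\gamma)+C_p.\tag{14}$$

**Step 2: the Laplacian.** Choose an integer $j_*\le20A$ such that $\theta=(s_*/s_0)^{1/j_*}$ lies in $[\varepsilon^{1/10},\varepsilon^{1/20}]$. Let $t_j$ be the time at which $s=s_j:=\theta^js_0$.

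During $[t_j,t_{j+1}]$ we use nested cells of $M_j\asymp\min(N,\theta^{-j}M)$ sites, obtained by merging square blocks of the original cells. Call their projection and form $\Pi_j$ and $\mathcal E_j$. Either $s_jM_j\ge c\varepsilon^{-10}$ or there is a single cell, and for $j=j_*-1$ there is a single cell. The Poincaré inequality on a square grid gives
$$\mathcal E_{j+1}(f)\le C\min\{\theta^{-1}\mathcal E_j(f),\|f\|^2\}.\tag{15}$$

The operator $sW$ degenerates at dead sites, so we replace it by
$$\mathcal L=sW+\Pi_j^\perp(1-w)\Pi_j^\perp=1-P+O(\varepsilon).$$
This annihilates constants. Let $\mathcal L_j$ be its value at $t_j$, and put $\vartheta=s/s_j$. We claim that $\mathcal L_j\gtrsim\mathcal E_j$, and that during the interval
$$(1-\delta)\bar{\mathcal L}\le\mathcal L\le(1+\delta)\bar{\mathcal L},\qquad \bar{\mathcal L}=\frac{\mathcal L_j}{\vartheta+(1-\vartheta)\mathcal L_j},\qquad\delta\lesssim\varepsilon\theta^{-3}.\tag{16}$$

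For $j=0$ the first assertion follows from (R1) and (R3). Assume it for $j$ and condition on the past at $t_j$. Stop also when $\mathcal L\le3\theta^{-1}\mathcal L_j$ first fails. Equation (16), proved up to and including that time, will show that this never happens before $\tau$.

*Test functions.* Put $[\![f]\!]^2=\theta^{-1}\mathcal L_j(f)$, and split $f=f_1+f_2$ with $f_1=\Pi_jf$. Let $K=[f_1,g]$, whose columns are $K_y=(f_1-f_1(y))g_y$. Then
$$s\|K\|_{\rm HS}^2+sW(f)+\|f_2\|^2\lesssim[\![f]\!]^2,\qquad \max f_1-\min f_1\lesssim\varepsilon^5\sqrt s\,[\![f]\!].\tag{17}$$
The first bound uses $\|K\|^2_{\rm HS}=2W(f_1)$, the stopping rule, and $\|f_2\|^2\le\mathcal E_j(f)$. The second holds because effective resistances in a square grid are at most logarithmic, so the squared oscillation is $\tilde O(\mathcal E_j(f)/M_j)$. In particular, $\|K_y\|\lesssim\varepsilon^5[\![f]\!]$ and $\|K\|\lesssim\varepsilon^5s^{-1/2}[\![f]\!]$.

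*Noise.* For a second function $f'$, a ring at $y$ changes $W(f_1,f')$ by
$$\Delta_y=\operatorname{Re}\sum_x[f'(x)-f'_1(y)]\,g_{xy}\,\xi_y(x),$$
$$\xi_y=-2\zeta_y\bar Kg_y+|\zeta_y|^2\frac{w_y}{s}(f_1-\mu_y)\bar g_y .$$
Here $\mu_y$ is the mean of $f_1$ with weights $F_{xy}$. We were free to subtract the constant $f'_1(y)$, since $W$ annihilates constants.

We have $\|(f_1-\mu_y)g_y\|\le\|K_y\|$ and $|f_1(y)-\mu_y|\le C\sqrt s\|K_y\|$. Consequently
$$\|\xi_y\|\lesssim\frac{\varepsilon^5}{s}[\![f]\!],\qquad\sum_y\|\xi_y\|^2\lesssim\frac{[\![f]\!]^2}{s^3},\qquad\sum_y|\xi_y(y)|^2\lesssim\frac{[\![f]\!]^2}{s^2}.$$

Splitting $f'=f'_1+f'_2$, and using $|g_{xy}|\le2\varepsilon$ for $x\ne y$, gives
$$|\Delta_y|\lesssim[\![f']\!]\,\big(\varepsilon\|\xi_y\|+|\xi_y(y)|\big).$$
Cauchy–Schwarz gives a second bound,
$$|\Delta_y|\lesssim\frac{\varepsilon^5}s[\![f]\!]\,\|(f'-f'_1(y))g_y\|.$$
The square of the last norm is $\tilde O([\![f']\!]^2)$ for each $y$, and its sum over $y$ is $\tilde O([\![f']\!]^2/s)$.

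Regard $\Delta_y$ as a bilinear form in the norm $[\![\cdot]\!]$. We have shown that it has norm $\tilde O(\varepsilon/s)$, and that both variance rates are $\tilde O(\varepsilon^2/s^3)$.

*Drift.* Insert Eq. (12) into $W(f_1,f')$. Since $[f_1,gug]=Kug+guK$, its first term contributes $\tilde O(\varepsilon s^{-2}[\![f]\!][\![f']\!])$. Its second term contributes exactly
$$\sum_y|\zeta_y|^2\Big\{\frac{w_y}s\sum_xF_{xy}[f_1(x)-f_1(y)][f'(x)-f'(y)]-(Wf_1)(y)(Wf')(y)\Big\}.$$
By Eqs. (11) and (17), this equals $2W(f_1,f')/s-\langle Wf_1,Wf'\rangle$ with an error of the same size.

So $V:=s\mathcal L$, for which $V(f_1,f')=s^2W(f_1,f')$, has drift $-\langle sWf_1,sWf'\rangle+\tilde O(\varepsilon[\![f]\!][\![f']\!])$ on this block. Here $sWf_1=\mathcal Lf_1$. We may also replace $sWf'$ by $\mathcal Lf'$. Indeed, $Wf_1$ vanishes at dead sites, so Eq. (11) gives $\|(1-w)\Pi_j^\perp sWf_1\|\lesssim\varepsilon[\![f]\!]$.

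The block $(f_2,f'_1)$ follows by symmetry. On the remaining block, $V(f_2,f'_2)=\langle f_2,(s-s^2F)f'_2\rangle$. By Step 1 its drift is $-(1-P)^2+O(\varepsilon)=-\mathcal L^2+O(\varepsilon)$, and its noise obeys the same bounds as above.

*Integration.* Restrict to functions of mean zero. Adding the blocks and applying Freedman's inequality, we find
$$V(t)=V(t_j)-\int_{t_j}^t\mathcal L^2dt'+\mathcal R(t),$$
where $\hat{\mathcal R}=\mathcal L_j^{-1/2}\mathcal R\mathcal L_j^{-1/2}$ has norm $\tilde O(\varepsilon s_j/\theta)$.

The matrix $X=\mathcal L_j^{-1/2}(V-\mathcal R)\mathcal L_j^{-1/2}$ starts at $s_j$ and obeys
$$\frac{dX}{dt}=-s^{-2}(X+\hat{\mathcal R})\mathcal L_j(X+\hat{\mathcal R}).$$
As long as $\|X^{-1}\|\le C/s$, it follows that $d(X^{-1})/dt=s^{-2}[\mathcal L_j+\tilde O(\varepsilon\theta^{-2})]$. Hence
$$sX^{-1}=\vartheta+(1-\vartheta)\mathcal L_j+\tilde O(\varepsilon\theta^{-2}).$$
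By continuity this holds throughout. The main term is at least $\theta$, so Eq. (16) follows.

At $t_{j+1}$, Eqs. (15) and (16) give
$$2\mathcal L(f)\ge\Big\langle f,\frac{\mathcal L_j}{\theta+\mathcal L_j}f\Big\rangle=\min_{f=h+h'}\big[\theta^{-1}\mathcal L_j(h)+\|h'\|^2\big]\gtrsim\mathcal E_{j+1}(f).$$
Replacing $\Pi_j$ by $\Pi_{j+1}$ changes $\mathcal L(f)$ by $O(\varepsilon)\|\Pi_{j+1}^\perp f\|^2$. This follows from Eq. (11), because $\Pi_j-\Pi_{j+1}$ maps into the range of $\Pi_j$. The induction is complete, and it has a bounded number of steps.

*Consequences for $P$.* Equation (16) implies
$$P(t)=\Phi P(t_j)+\tilde O(\varepsilon\theta^{-3}),\qquad\Phi=\frac{\vartheta}{\vartheta+(1-\vartheta)\mathcal L_j},\qquad0\le\Phi\le1.\tag{18}$$
At $t_{j+1}$, the bound $\mathcal L_j\gtrsim\Pi_j^\perp$ gives $\Phi^2\le\Phi\le\Pi_j+\tilde O(\theta)$. As $\Phi$ commutes with $1-\mathcal L_j=P(t_j)+O(\varepsilon)$, we get
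$$\|P(t_{j+1})v\|\lesssim\theta^{1/2}\|v\|+M_j^{-1/2}\|v\|_1 .$$
During the next interval $1/M_j\le Cs\varepsilon^3$, because $sN\ge\varepsilon^{-3}$. For the first interval, (R1) gives $\|P(0)v\|\le C(s_0\varepsilon^4)^{1/2}\|v\|_1$. By Eq. (18), at all times
$$\|Pv\|\lesssim\theta^{1/2}\|v\|+(s\varepsilon^3)^{1/2}\|v\|_1.\tag{19}$$

**Step 3: fourth moments.** If $x,x'\in\bar U$ are still live at time $t\le\tau$, Eq. (10) gives
$$g_{xx'}(t)-g_{xx'}(0)=\int_0^t(gug)_{xx'}dt'+\mathcal M_{xx'}(t)+O(s_0).\tag{20}$$
The martingale $\mathcal M_{xx'}$ collects the rings at $y\notin\{x,x'\}$. Its jumps are $O(\varepsilon^2)$, and its variance rate is at most $C\langle F_x,F_{x'}\rangle$, where $F_x=(|g_{xy}|^2)_{y\in U}$.

Let $\beta$ be the supremum of $\sqrt s\,\|F_x\|$ over $x\in\bar U$ and $t<\tau$. Fix a live $x$ and put $h(y)=\int_0^t|(gug)_{xy}|\,dt'$. For live $y\neq x$, Eq. (20) and (R1) give
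$$F_x(y)\lesssim\varepsilon^4+\int_0^t(FF_x)(y)\,dt'+h(y)^2 .$$
Multiply by $F_x(y)$ and sum over $y$. The term $y=x$ is $O(1)$, so
$$\|F_x\|^2\lesssim\frac{\varepsilon^4}s+\|F_x\|\Big(\int_0^t\|FF_x\|\,dt'+\|h\|_4^2\Big).$$

The vector $gug_x$ has maximum norm $O(\varepsilon/s)$ and Euclidean norm $O(\varepsilon s^{-3/2})$. Hence $\|h\|_4^2\le C\varepsilon^2/\sqrt s$. By Eq. (19), $\|FF_x\|\lesssim s^{-3/2}(\theta^{1/2}\beta+\varepsilon^{3/2})$. Thus
$$\beta^2\lesssim\varepsilon^4+\beta(\theta^{1/2}\beta+\varepsilon^{3/2}),$$
and $\beta\lesssim\varepsilon^{3/2}$. It follows that $|\mathcal M_{xx'}|\lesssim\varepsilon^{3/2}$ up to and including $\tau$.

**Step 4: the stopping time is not reached.** Put $v_y=g_{yy}-1$ at live sites and $v_y=0$ at dead ones, so that $u=v+O(\varepsilon^2)$. Since $(gug)_{xx}=(Qu)_x$, Eq. (20) gives
$$\|v(t)\|_p\le\tilde O(N^{1/p}\varepsilon^{3/2})+\int_0^t\|Q\|_{p\to p}\|v\|_p\,dt'.$$
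Take $p=20A$. Gronwall's lemma and Eq. (14) give $\max_y|u_y|\lesssim\varepsilon^{1.45}$.

Then $|(gug)_{xx'}|\lesssim\varepsilon^{1.45}/s$ for all $x,x'\in\bar U$. By Eq. (20), every live entry has moved by $\tilde O(\varepsilon^{1.45})<\varepsilon/2$, up to and including $\tau$. So $\tau$ is not reached.

In the last interval $\Pi_j=\Pi_U$. The operator $1-\mathcal L$ fixes constants, so Eq. (18) gives $\|P-\Pi_U\|\lesssim\theta^{1/2}\le\varepsilon^{1/40}$ at the end. Restricting to the live sites costs $O(\varepsilon^2)$. Equation (13) gives $\|s_*Q\|\lesssim\varepsilon^{1/2}$. ∎

### D. Thinning the undecided sites

We prove Proposition 3. Keep each site of $U$ independently with probability
$$\rho=\frac{1-e^{-s}}{1-e^{-s'}}=\frac s{s'}\,(1+O(s')),$$
so that $\rho\ge cs^{0.1}$. Declare the other sites present. The kept sites $U'$ form a state with parameter $s'$, and the law of the sample is unchanged.

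Put $\Xi=s'1_{U'}-s1_U$. Its entries are independent and bounded by $s'$, with mean $O(ss')$ and variance $O(ss')$. Freedman's inequality and Eq. (4) give, for $x,x'\in\bar U$,
$$\|g\Xi g\|\lesssim\frac{\sqrt{s'}}s,\qquad\|g\Xi g_x\|\lesssim\sqrt{\frac{s'}s},\qquad|g_x^{\mathsf T}\Xi g_{x'}|\lesssim\sqrt{s'}.$$
Norms here are over the old set $U$.

The new matrix satisfies $g'=g-g\Xi g+g\Xi g\Xi g'$. Since $\|g\Xi g\|\,\|\Xi\|\lesssim s^{0.35}$, we obtain in turn
$$\|g'_x\|\lesssim s^{-1/2},\qquad\|g'_x-g_x\|\lesssim s^{-0.15},\qquad|g'_{xx'}-g_{xx'}|\lesssim s^{0.35}.$$
In particular, $\sqrt{s'}\,\|g'_x-g_x\|\lesssim s^{0.3}$. Together with Eq. (4) for $g'$, this shows that $P'-(s'/s)P[U']$ and $s'Q'-s'Q[U']$ have absolute row sums $\tilde O(s^{0.3})$.

The rows of $P-\Pi_U$ and of $sQ$ have norm $O(\sqrt s)$. By Eq. (5), restricting either matrix to $U'$ and multiplying by $s'/s$ gives $\tilde O$ of its old norm plus $\tilde O(s^{0.4})$. Finally, $s'|U'|/(sN)=1+\tilde O(\sqrt{s'})$, so $(s'/s)\Pi_U[U']=\Pi_{U'}+\tilde O(\sqrt{s'})$. ∎

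### E. Transmission at a real energy

We now prove the theorem. Start from the state of Proposition 1.

A *round* consists of Proposition 2, followed by a bounded number of uses of Proposition 3 that raise $s$ to $\varepsilon$. Put $\varepsilon'=\varepsilon^{1/10}$. After the round,
$$s=\varepsilon'^{10},\qquad N\asymp\varepsilon'^{-40},\qquad\|P-\Pi_U\|+\|sQ\|=o(1),$$
and the entries of $g[\bar U]$ have changed by at most $\varepsilon'^2/2$. The new state is $\varepsilon'$-regular with a single cell, $A=41$ and $\gamma=1/2$. Indeed, (R3) holds in the form $sW=w-P\ge\frac12\Pi_U^\perp$.

From the second round on, all constants depend only on $E$. Hence there is $\varepsilon_*=\varepsilon_*(E)$ such that each of these rounds with $\varepsilon\le\varepsilon_*$ succeeds with probability at least $1-\varepsilon$. The first round succeeds with probability tending to one as $q\to0$.

The successive values of $\varepsilon$ are $q^{1/500},q^{1/5000},\dots$, so the failure probabilities and the changes of $g[\{a,b\}]$ are summable. We take $\varepsilon_*$ small enough that both sums are small. Stop after the use of Proposition 2 in the last round with $\varepsilon\le\varepsilon_*$, in which $\varepsilon>\varepsilon_*^{10}$.

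With probability at least $1/2$, we have then reached a state with
$$N\le C,\qquad c\le s\le1,\qquad w_a,w_b\ge c,\qquad sW\ge\tfrac12\Pi_U^\perp,$$
and with all entries of $g[\bar U]$ bounded by $C$. From here on $c$ and $C$ depend only on $E$.

**A large minor.** The bounds on $w_a$ and $w_b$ link $a$ and $b$ to $U$ by entries of modulus at least $c$. The bound on $W$ provides such an entry across every cut of $U$. So there is a path from $a$ to $b$ in $\bar U$ along which all entries have modulus at least $c$.

For $S\subset U$ let $\Delta_S=\det g[\{a\}\cup S,\{b\}\cup S]$. Take a shortest path $a=x_0,\dots,x_r=b$ along nonzero entries. The matrix $(g_{x_ix_{j+1}})_{0\le i,j<r}$ is triangular with nonzero diagonal, so $\max_S|\Delta_S|>0$.

Symmetric matrices of bounded size, with bounded entries and such a path of links of modulus at least $c$, form a compact set. Therefore $|\Delta_S|\ge c$ for some $S$.

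**Removing the absorption.** Let $\mathcal D(S)$ be the matrix $H_Y-E+(s/m)1_U$ with the sites of $S$ deleted, and let $D=\det\mathcal D(\emptyset)$. By Jacobi's identity,
$$|\det\mathcal D(S)|=|D\det(mg)[S]|\le C|D|\qquad(S\subset\bar U).$$
By the same identity, for $S\subset U$ the $(a,b)$ cofactor of $\mathcal D(S)$ is $\pm Dm^{|S|+1}\Delta_S$.

Suppose that the remaining vacancies turn out to be $S'\subset U$. Write $\mathcal G_{ab}=\mathsf n(S')/\mathsf d(S')$ by Cramer's rule in Eq. (1). The cofactor $\mathsf n(S')$ does not involve $\sigma$.

A determinant is affine in each diagonal entry. Hence $\mathsf d(S')$ is a linear combination, with bounded coefficients, of the numbers $\det\mathcal D(S)$, $S\subset\bar U$. This gives $|\mathsf d(S')|\le C|D|$ for every $S'$.

Likewise, the cofactor of $\mathcal D(S)$ is a bounded linear combination of the numbers $\mathsf n(S')$, $S'\supset S$. So $|\mathsf n(S')|\ge c|D|$ for some $S'$.

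For that outcome $T(E)\ge c$. Its conditional probability is at least $\min(e^{-s},1-e^{-s})^N\ge c$. ∎

## IV. Summary and Conclusion

We have proved that the corner-to-corner transmission of the weakly diluted square lattice remains of order one, with probability bounded below, from slightly above the mean free path up to any power of it. The bound holds at a fixed real energy and depends on nothing but that energy. It turns the offset seen numerically in Refs. [5,6] into a theorem in the dilute limit.

The result also restricts any decay law at these energies. If $\langle T\rangle\le Be^{-L/\xi}$ for all $L$, with $B$ at most a power of $1/q$, then $\xi$ exceeds every power of $1/q$ as $q\to0$. A bound $\langle T\rangle\le BL^{-\alpha}$ with such a prefactor and a fixed $\alpha>0$ is impossible for small $q$.

The theorem does not establish a delocalized phase in the thermodynamic limit. It is compatible with the scaling prediction of a finite localization length that is exponentially large in $1/q$. It shows instead that a plateau must appear on all polynomial scales whether or not such a phase exists.

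We have not computed the height of the plateau or a numerical value of $q_0$, so we make no claim at the particular dilutions that were simulated. Algebraic-integer energies, including the band center, and the triangular lattice are not covered.
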